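\documentclass{article}

\usepackage{amsmath,amssymb}

\newcommand{\Au}{{\bf (A.1)}}
\newcommand{\Ad}{{\bf (A.2)}}
\newcommand{\At}{{\bf (A.3)}}
\newcommand{\Aq}{{\bf (A.4)}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hel}{\mathrm{Hel}}
\newcommand{\CQFD}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\proof}{\noindent{\bf Proof: }}

\newtheorem{Theo}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Remark}{Remark}

\begin{document}

\title{Convex support estimation in high dimension via kernel smoothing of a high power of the frontier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how the minimax risk for estimating a convex body of $\R^d$ from $n$ uniform points depends on $d$. The known upper and lower bounds differ by a factor $d$. We prove that the risk is of order $n^{-2/(d+1)}$, with absolute constants, as soon as $n\geq d^{ad}$ for an absolute constant $a$, and that it is at most $\log d$ times larger for every $n$. As a consequence, a convex body can be estimated to any fixed accuracy from $2^{O(d\log\log d)}$ points instead of $2^{O(d\log d)}$. The same holds for log-concave densities. The method smooths a high power of the frontier and takes a root afterwards.
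\end{abstract}

\section{Introduction}

Let $X_1,\dots,X_n$ be independent random vectors, uniformly distributed on an unknown convex body $S\subset\R^d$, $d\geq2$. Denoting the volume by $|\cdot|$, consider the minimax risk
$$
R_{n,d}=\inf_{\hat S}\,\sup_{S}\ \E\,\frac{|S\triangle\hat S|}{|S|},
$$
where the supremum runs over all convex bodies and the infimum over all set-valued estimators. For fixed $d$, this risk is of order $n^{-2/(d+1)}$, and the convex hull of the sample attains this rate~\cite{KorTsy,MamTsy,Brunel}. We address the dependence on $d$. It matters more than a multiplicative constant usually does: a factor $L$ in the risk is a factor $L^{(d+1)/2}$ in the sample size.

The least favorable body for the convex hull is the ball~\cite{Groemer}. There, $n^{2/(d+1)}$ times its risk tends to a constant of order $d$~\cite{Wieacker,Aff}, and about $d^{d/2}$ points are needed before the hull captures a fixed share of the volume~\cite{Bonnet}. The classical entropy bounds~\cite{Dudley,Bron} rest on uniform approximation of the frontier and do no better. In the other direction, Kur, Dagan and Rakhlin~\cite{KDR} proved that $R_{n,d}\geq c\,n^{-2/(d+1)}$ with $c$ absolute. To our knowledge, the remaining factor $d$ had not been reduced. In particular, the sample size needed for a fixed accuracy was only known to lie between $2^{\Omega(d)}$ and $2^{O(d\log d)}$. The same question arises for log-concave densities, where the available upper bounds carry a factor $d^{O(d)}$ or an unspecified function of $d$~\cite{KimSam,DKS,CDSS,KDR}.

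We prove that, for some absolute constants $a,c,C>0$ and all $d\geq2$,
\begin{eqnarray}
\label{main1}
c\,n^{-2/(d+1)}\ \leq\ R_{n,d}&\leq& C\,n^{-2/(d+1)}\qquad\qquad\ \mbox{if } n\geq d^{ad},\\
\label{main2}
c\,n^{-2/(d+1)}\ \leq\ R_{n,d}&\leq& C\,(\log d)\,n^{-2/(d+1)}\quad\mbox{for all } n\geq1.
\end{eqnarray}
The first line settles the order of the asymptotic minimax constant, and shows that the convex hull is suboptimal by a factor $d$. The second shows that $d^{\Omega(d)}$ observations are not needed. It does not close the gap entirely, since a factor $\log d$ remains when $n<d^{ad}$.

Our method bears a resemblance to that of Girard and Jacob~\cite{GJ}. Instead of relying on extreme points, they smooth a high power $g^p$ of the frontier $g$ and take the $p$-th root, which divides the relative error by $p$. Here, a relative error $\eps$ on the volume requires a relative error $\eps/d$ on the frontier, so the useful power is $p=d$. We apply the kernel to the quantile transform of $g^p$ rather than to $g^p$ itself. The bias then depends neither on $p$ nor on the body.

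A gain of a factor $d$ has been observed for the approximation of the ball by polytopes that may cross its boundary~\cite{LSW,Kur}, and a dilated convex hull is proposed in~\cite{BalRei}. These results do not bound the risk uniformly over all bodies. Our estimators select a body from a finite list and are not meant for computation.

The problem is reduced to an entropy bound in Section~\ref{notations}. Sample sizes below and above $d^{ad}$ are treated in Sections~\ref{small} and~\ref{large}, and log-concave densities in Section~\ref{logc}. Open questions are collected in Section~\ref{futur}, and auxiliary results in the appendix.

\section{Notations and assumptions}
\label{notations}

Throughout, $m=d-1$, and $c,C$ are positive absolute constants which may change from line to line. We denote by $\|\cdot\|$ the Euclidean norm, by $B$ and $\mathbb S$ the unit ball and sphere of $\R^d$, and by $\kappa_d\leq(C/d)^{d/2}$ the volume of $B$. The standard Gaussian density on $\R^m$ is $K$, $Z$ is a random vector with this density, and $K_h(x)=K(x/h)/h^m$.

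A body $S$ with the origin in its interior is described by its gauge $\phi(\theta)=\inf\{t>0:\theta\in tS\}$, which is convex, or by its frontier $g=1/\phi$. Its polar body is $S^\circ$. A preliminary affine transformation will allow us to assume:

\medskip
\Au: $\frac12B\subset S\subset 4dB$,

\Ad: $|S|\,|S^\circ|\leq 2^d\kappa_d^2$.
\medskip

\noindent Under \Au, $\phi$ is $2$-Lipschitz and $\|\theta\|/(4d)\leq\phi(\theta)\leq2\|\theta\|$. Each of the $2d$ hyperplanes $\{\theta_j=\pm1\}$ is called a chart and is identified with $\R^m$. The integral over a chart of a function homogeneous of degree $-d$ equals its integral over the corresponding hemisphere. In particular,
\begin{equation}
\label{vol}
|S\triangle S'|=\frac1d\int_{\mathbb S}|g^d-g'^d|=\frac1d\sum_{\rm charts}\int_{I}|g^d-g'^d|,\qquad I=[-1,1]^m.
\end{equation}
We are thus led to probability densities $f$ on $I$ such that

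\medskip
\At: $f=g^p$, where $p\geq m+1$ and $1/g$ is positive and convex,

\Aq: $\log f$ is $\Lambda$-Lipschitz, with $\Lambda\geq2$.
\medskip

Let $H(\eps)$ be the logarithm of the smallest number of classes in a partition of the bodies satisfying \Au, \Ad\ such that $|S\triangle S'|\leq\eps|S|$ whenever $S$ and $S'$ are in the same class.

We use the following form of the Le Cam--Birg\'e theorem~\cite{Birge,BBS}. Write $\Hel^2(f,f')=\int(\sqrt f-\sqrt{f'})^2$. Given a finite set $\mathcal N$ of densities, there is an estimator $\hat f\in\mathcal N$ such that, for $n$ observations from any density $f$ and all $t>0$, with probability at least $1-e^{-t}$,
\begin{equation}
\label{select}
\Hel^2(f,\hat f)\leq C\Big(\min_{f'\in\mathcal N}\Hel^2(f,f')+\frac{1+\log\#\mathcal N+t}{n}\Big).
\end{equation}

\begin{Lem}
\label{risk}
There are absolute constants $C_\star,c_\star>0$ such that $R_{n,d}\leq C\eps$ whenever $n\geq C_\star^d$, $n^{-2/3}\leq\eps\leq c_\star$ and $H(\eps)\leq n\eps$.
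\end{Lem}
\proof Standardize the data with the empirical mean and covariance of the first half of the sample. This leaves the loss unchanged. Choose one body in each class, and apply (\ref{select}) to their uniform densities and to the second half of the sample. This defines $\hat S$.

Suppose first that the standardized body satisfies \Au, \Ad. For uniform densities,
$$
\frac{|S\triangle S'|}{\max(|S|,|S'|)}\leq\Hel^2\leq2\,\frac{|S\triangle S'|}{|S|}.
$$
Thus (\ref{select}) gives $\E\,\Hel^2\leq C\eps$ and, for $c_\star$ small, $\PP(\Hel^2>1/2)\leq e^{-cn}$. If $\Hel^2\leq1/2$, then $|\hat S|\leq2|S|$ and the loss is at most $2\Hel^2$. In all cases it is at most $2(8d)^d$. The risk is therefore at most $C\eps$ for $C_\star$ large.

By Lemma~\ref{standard}, the standardization fails with probability at most $(Cd^4/\sqrt n)^d$. Even then, $S$ contains points with unit empirical variance in every direction. It thus has width at least $2$ and, by John's theorem, contains a ball of radius $1/d$. The loss is then at most $2(4d^2)^d$, and this event contributes at most $2(Cd^6/\sqrt n)^d\leq2n^{-2/3}$.
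\CQFD

\section{Moderate sample sizes}
\label{small}

This section bounds the entropy of the densities satisfying \At, \Aq. Let $f_i(\cdot\,|\,t_1,\dots,t_{i-1})$ be the conditional density of the $i$-th coordinate under $f$ given the previous ones, and let $\Phi$ be the standard Gaussian distribution function. The quantile transform $T:\R^m\to I$ of Knothe~\cite{Knothe} is defined by
$$
\int_{-1}^{T_i(x)}f_i\big(t\,|\,T_1(x),\dots,T_{i-1}(x)\big)\,dt=\Phi(x_i),\qquad i=1,\dots,m.
$$
The coordinate $T_i$ depends on $x_1,\dots,x_i$ only. The derivative $\partial_iT_i=\Phi'(x_i)/f_i$ is continuous and bounded, and
\begin{equation}
\label{knothe}
f(T(x))\prod_{i=1}^m\partial_iT_i(x)=K(x).
\end{equation}
For $0<h<1$, we introduce
$$
T_h=K_h*T,\qquad J_h=\prod_{i=1}^m\partial_iT_{h,i}.
$$
The map $T_h$ is smooth, triangular and valued in $I$. By \Aq, $\log f_i$ is $\Lambda$-Lipschitz on $[-1,1]$, so that $f_i\leq2\Lambda$ and
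\begin{equation}
\label{lowder}
\partial_iT_{h,i}(x)\geq\frac{\E\,\Phi'(x_i+hZ_i)}{2\Lambda}\geq\frac{e^{-x_i^2/2}}{8\Lambda}.
\end{equation}
Hence $T_h$ is injective, with Jacobian $J_h$.

The next lemma shows that smoothing loses a mass at most $mh^2$, whatever $f$ and $p$. Its proof is the transport argument for the Borell--Brascamp--Lieb inequality~\cite{Borell,BL}, applied to the translates of a single map. Translates of a transport map are also compared in~\cite{Koles}, in order to prove regularity results.

\begin{Lem}
\label{bias}
Under \At, \Aq, for all $x\in\R^m$,
$$
f(T_h(x))\,J_h(x)\geq q(x):=\Big(\frac{1-h^2}{2\pi}\Big)^{m/2}\exp\Big(-\frac{\|x\|^2}{2(1-h^2)}\Big).
$$
Moreover, $q\leq K$ and $\int q=(1-h^2)^m\geq1-mh^2$.
\end{Lem}
\proof Since $p\geq m+1$, the function $f^{-1/(m+1)}=(1/g)^{p/(m+1)}$ is convex. Let $X=x+hZ$. Jensen's inequality, (\ref{knothe}) and H\"older's inequality with $m+1$ equal exponents yield
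\begin{eqnarray*}
f(T_h(x))^{-1/(m+1)}&\leq&\E\Big(\frac{1}{K(X)}\prod_{i=1}^m\partial_iT_i(X)\Big)^{1/(m+1)}\\
&\leq&\Big(\E\frac1{K(X)}\ \prod_{i=1}^m\E\,\partial_iT_i(X)\Big)^{1/(m+1)}.
\end{eqnarray*}
The last product is $J_h(x)$, and a Gaussian integration gives $\E(1/K(X))=1/q(x)$. The properties of $q$ are immediate.
\CQFD

\begin{Lem}
\label{powers}
Let $0<\eps\leq1/2$. The densities satisfying \At, \Aq\ can be partitioned into classes of $L^1$ diameter at most $10\eps$, the logarithm of whose number is at most
$$
\Big(\frac{m\Lambda}{\eps}\Big)^{C}\Big(\frac{C}{\eps}\log\frac{m\Lambda}{\eps}\Big)^{m/2}.
$$
\end{Lem}
\proof Set
$$
h^2=\eps/m,\qquad b=h/\sqrt2,\qquad \eta=\eps^2/(8m^2\Lambda),\qquad \delta=h^2\eta/3.
$$
We have $K_h=K_b*K_b$ and $\int|\partial_iK_b|\leq2/h$. Thus each of the $2m$ functions $T_{h,i}$ and $\frac h2\partial_iT_{h,i}$ is of the form $K_b*u$ with $|u|\leq1$. By Lemma~\ref{smooth}, there is a partition with the announced number of classes such that, within a class, each of these functions varies by at most $\delta$ in $L^2(K(x)dx)$.

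Let $f$ and $f'$ be in the same class, with smoothed transforms $T_h$ and $T'_h$. Let $G$ be the set of $x$ such that, for all $i$,
$$
e^{-x_i^2/2}\geq\eps/m,\qquad|T_{h,i}-T'_{h,i}|(x)\leq\eta,\qquad|\partial_iT_{h,i}-\partial_iT'_{h,i}|(x)\leq\eta.
$$
The bound $\PP(|Z_i|>t)\leq e^{-t^2/2}$ and Markov's inequality give
$$
\PP(Z\notin G)\leq\eps+\frac{5m\delta^2}{h^2\eta^2}\leq2\eps.
$$
On $G$, we have $\|T_h-T'_h\|\leq\eps/\Lambda$, so that $f'(T_h)\geq(1-\eps)f'(T'_h)$. Besides, (\ref{lowder}) entails $\partial_iT_{h,i}\geq(1-\eps/m)\,\partial_iT'_{h,i}$, so that $J_h\geq(1-\eps)J'_h$. Applying Lemma~\ref{bias} to both densities, we obtain
$$
\min(f,f')(T_h)\,J_h\geq(1-\eps)^2q\quad\mbox{on }G.
$$
Since $T_h$ is injective and $\int_Gq\geq1-3\eps$, a change of variable gives $\int\min(f,f')\geq1-5\eps$, that is, $\int|f-f'|\leq10\eps$.
\CQFD

\begin{Remark}
The exponent $p$ enters this bound only through $\Lambda$. Since $|t^p-1|\geq\frac12\min(1,p|\log t|)$, two frontiers in the same class have a relative difference of order $\eps/p$ on most of the mass of $g^p$. This gain resembles that of~\cite{GJ}. With $p=d$, it supplies the factor that uniform approximation of $g$ misses.
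\end{Remark}

\begin{Theo}
\label{thsmall}
For all $0<\eps\leq1/2$,
\begin{equation}
\label{H1}
H(\eps)\leq\Big(\frac d\eps\Big)^C\Big(\frac C\eps\log\frac d\eps\Big)^{(d-1)/2}.
\end{equation}
Consequently, for every $a\geq1$ there is $C(a)$ such that, if $n\leq d^{ad}$,
$$
R_{n,d}\leq C(a)\,(\log d)\,n^{-2/(d+1)}.
$$
\end{Theo}
\proof In each chart, let $\mu=\int_Ig^d$. Under \Au, the density $g^d/\mu$ satisfies \At\ with $p=d$ and \Aq\ with $\Lambda=8d^2$. Also, $\log\mu$ lies in a fixed interval of length $Cd\log d$. Split this interval into pieces of length at most $\eps$, apply Lemma~\ref{powers}, and take the common refinement over the $2d$ charts. Within a class,
$$
\int_I|g^d-g'^d|\leq10\eps\mu+|\mu-\mu'|\leq12\eps\mu
$$
in every chart. By (\ref{vol}), $|S\triangle S'|\leq12\eps|S|$. Replacing $\eps$ by $\eps/12$ proves (\ref{H1}).

For $\eps\geq d^{-2a}$, this gives $H(\eps)\leq(C_1\log d/\eps)^{m/2}$, where $C_1$ depends only on $a$. Take $\eps=C_0(\log d)\,n^{-2/(d+1)}$ with $C_0\geq\max(C_1,2)$. If $\eps>c_\star$, the empty set has risk $1\leq\eps/c_\star$. Otherwise, $n\geq C_\star^d$ provided $C_0$ is large enough, and $H(\eps)\leq n^{m/(d+1)}\leq n\eps$. Lemma~\ref{risk} concludes the proof.
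\CQFD

\section{Large sample sizes}
\label{large}

We now remove the logarithm when $n\geq d^{ad}$. In this range, the power $g^d$ can be linearized around a pilot body. The remaining error is then halved repeatedly, by smoothing the signed square root of the residual.

Let $c_0$ be a small absolute constant and $\eps_0=(c_0/d^3)^4$. Gauges are $2$-Lipschitz and bounded by $2$ on $\mathbb S$. Rounding their values on a net therefore partitions the bodies satisfying \Au, \Ad\ into at most $\exp(d^{Cd})$ coarse classes, within which gauges differ by at most $\eps_0/(4d^2)$ on $\mathbb S$. Fix a coarse class and a member $S_0$, with gauge $\phi_0$. Any two gauges of this class satisfy
\begin{equation}
\label{coarse}
|\phi-\phi'|\leq(\eps_0/d)\,\phi_0\quad\mbox{on }\R^d.
\end{equation}
In a given chart, we introduce
$$
v=\frac1d\int_{\R^m}\frac{\phi_0(x)^{-d}}{1+\|x\|^2}\,dx,\qquad\omega(x)=\frac{\phi_0(x)^{-d-1}}{v\,(1+\|x\|^2)},\qquad[u]_r=\int_{D_r}|u|\,\omega,
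$$
where $D_r$ is the centered ball of $\R^m$ with radius $\sqrt{2d}+r$. Note that $\int\phi_0\,\omega=d$ and that $\log\omega$ is $13d^2$-Lipschitz. On $D_2$, we have $\|x\|\leq3\sqrt d$ and $\phi_0\leq7\sqrt d$.

\begin{Lem}
\label{halving}
Let $0<\eps\leq\eps_0$, $\tau=\eps^{1/4}$ and $0\leq r\leq1-\tau$. Let $\mathcal A$ be a set of gauges from the coarse class, with diameter at most $\eps$ for $[\cdot]_{r+\tau}$. Then $\mathcal A$ can be partitioned into at most $\exp((C/\eps)^{m/2})$ classes with diameter at most $\eps/2$ for $[\cdot]_r$.
\end{Lem}
\proof Fix $\phi_1\in\mathcal A$ and an absolute constant $N\geq1$, to be chosen later. The proof has four steps.

\medskip\noindent{\it Windows.} Let $w$ be the density on $\R^m$ proportional to $e^{-\|x\|/\tau}$, and let $W$ have density $w$. Then $\|W\|$ is Gamma distributed. For $c_0$ small,
$$
\E\|W\|=m\tau,\qquad\E\, e^{13d^2\|W\|}=(1-13d^2\tau)^{-m}\leq2.
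$$
It follows that $\bar\omega=w*(\omega{\bf 1}_{D_2})$ satisfies $\omega/2\leq\bar\omega\leq2\omega$ on $D_1$. For $x\in D_1$ and $y\in D_2$, let $\pi_y(x)=\omega(y)w(x-y)/\bar\omega(x)$, so that
\begin{equation}
\label{unity}
\int_{D_2}\pi_y(x)\,dy=1,\qquad\int_{D_1}\pi_y(x)\,dx\leq4.
\end{equation}
Define
$$
A(y)=\nabla^2(w*\phi_1)(y)+\tau\,\mathrm{Id},\qquad\Sigma(y)=\frac{\eps\,\phi_0(y)}{N^2d^2}\,A(y)^{-1}.
$$
Let $Q_y$ be the orthogonal projection of $L^2(\R^m)$ onto the functions whose Fourier transform is supported by $E_y=\{\xi:\xi^\top\Sigma(y)\xi\leq1\}$. Extending functions by zero, we define an operator on $L^2(D_1)$ by
$$
\Pi=\int_{D_2}\sqrt{\pi_y}\,Q_y\sqrt{\pi_y}\,dy.
$$
By (\ref{unity}), $0\leq\Pi\leq\mathrm{Id}$. Since $\phi_0\geq\phi_1/2$, (\ref{unity}) and Lemma~\ref{affine} give
\begin{equation}
\label{trace}
\mathrm{tr}\,\Pi\leq\frac{4}{(2\pi)^m}\int_{D_2}|E_y|\,dy\leq4\kappa_m\Big(\frac{2N^2d^2}{\eps}\Big)^{m/2}d\,2^d\kappa_d\leq\Big(\frac{CN^2}{\eps}\Big)^{m/2}.
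\end{equation}

\medskip\noindent{\it Increments of the residual.} Let $\chi$ be a $(2/\tau)$-Lipschitz function valued in $[0,1]$, equal to $1$ on $D_r$ and to $0$ outside $D_{r+\tau/2}$. Write $s(t)=\mathrm{sign}(t)|t|^{1/2}$. To each $\phi\in\mathcal A$, associate
$$
u=\phi-\phi_1,\qquad\psi=\chi\,\sqrt{\bar\omega}\;s(u),\qquad\psi_y=\sqrt{\pi_y}\,\psi=\sqrt{\omega(y)}\,\beta_y\,s(u),
$$
where $\beta_y=\chi\sqrt{w(\cdot-y)}$. Let $M_y=\int_{D_{r+\tau}}|u(x)|\,w(x-y)\,dx$. The diameter assumption entails
\begin{equation}
\label{mass}
\|\psi\|_2^2\leq2\eps,\qquad\int_{D_2}\omega(y)M_y\,dy\leq2\eps.
\end{equation}
Fix $y\in D_2$ and consider the random step $z=\Sigma(y)^{1/2}Z\,{\bf 1}\{\|Z\|\leq4\sqrt m\}$. Since $A(y)\geq\tau\,\mathrm{Id}$, we have $\|Nz\|^2\leq112\,\tau^3$. Thus $\|Nz\|\leq\tau/2$ for $c_0$ small.

The difference $\beta_y(x+z)-\beta_y(x)$ vanishes unless $x+z\in D_{r+\tau}$, and its absolute value is at most $(C/N)\sqrt{w(x+z-y)}$. Together with $|s(t)-s(t')|^2\leq2|t-t'|$, this yields
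$$
\|\psi_y(\cdot+z)-\psi_y\|_2^2\leq C\omega(y)\Big(\frac{M_y}{N^2}+\int\beta_y^2(x)\,|u(x+z)-u(x)|\,dx\Big).
$$
By Lemma~\ref{incr}, the last integral is at most
$$
\frac CN\,M_y+\frac1N\Big((w*\phi_1)(y+Nz)+(w*\phi_1)(y-Nz)-2(w*\phi_1)(y)\Big).
$$
The Hessian of $w*\phi_1$ is the convolution of $w$ with a measure valued in the nonnegative matrices, and $\log w$ is $(1/\tau)$-Lipschitz. This Hessian is therefore at most $2A(y)$ within distance $\tau/2$ of $y$. Hence the second difference above is at most $2N^2z^\top A(y)z$, whose expectation is at most $2\eps\phi_0(y)/d$. Integrating over $y$, and using (\ref{mass}) and $\int\phi_0\,\omega=d$, we get
\begin{equation}
\label{stab}
\int_{D_2}\E\|\psi_y(\cdot+z)-\psi_y\|_2^2\,dy\leq C\eps/N.
\end{equation}

\medskip\noindent{\it Projection.} For $\xi\notin E_y$,
$$
\E\big(1-\cos(\xi^\top z)\big)\geq1-e^{-1/2}-2\,\PP(\|Z\|>4\sqrt m)\geq1/4.
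$$
Plancherel's identity, (\ref{unity}) and (\ref{stab}) thus give
$$
\langle\psi,(\mathrm{Id}-\Pi)\psi\rangle=\int_{D_2}\|\psi_y-Q_y\psi_y\|_2^2\,dy\leq C\eps/N.
$$
Let $\mathcal V$ be spanned by the eigenvectors of $\Pi$ with eigenvalue at least $1/2$. This space does not depend on $\phi$, and the squared distance from $\psi$ to $\mathcal V$ is at most $2C\eps/N$. Choose $N$ so that this distance is at most $\sqrt\eps/100$. By (\ref{trace}), $\dim\mathcal V\leq(C/\eps)^{m/2}$.

\medskip\noindent{\it Partition.} Cover the ball of $\mathcal V$ with radius $\sqrt{2\eps}$ by $C^{\dim\mathcal V}$ balls of radius $\sqrt\eps/100$. Classify $\phi$ according to a ball containing the projection of $\psi$. If $\phi$ and $\phi'$ are in the same class, then $\|\psi-\psi'\|_2\leq\sqrt\eps/25$. Since $|t-t'|\leq|s(t)-s(t')|\,(|s(t)|+|s(t')|)$, the Cauchy--Schwarz inequality yields
$$
[\phi-\phi']_r\leq2\|\psi-\psi'\|_2\,(\|\psi\|_2+\|\psi'\|_2)\leq\eps/2,
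$$
which ends the proof.
\CQFD

\begin{Theo}
\label{thlarge}
For all $0<\eps<1$,
\begin{equation}
\label{H2}
H(\eps)\leq d^{Cd}+(C/\eps)^{(d-1)/2}.
\end{equation}
Consequently, there is an absolute constant $a$ such that $R_{n,d}\leq Cn^{-2/(d+1)}$ for all $n\geq d^{ad}$.
\end{Theo}
\proof By (\ref{coarse}), a coarse class has diameter at most $\eps_0$ for $[\cdot]_1$ in every chart. Let $\eps_k=2^{-k}\eps_0$, $r_0=1$ and $r_{k+1}=r_k-\eps_k^{1/4}$. All the $r_k$ are nonnegative for $c_0$ small. Apply Lemma~\ref{halving} $k$ times in each chart, and take the common refinement. The logarithm of the total number of classes is at most
$$
d^{Cd}+2d\sum_{j<k}(C/\eps_j)^{m/2}\leq d^{Cd}+(C/\eps_k)^{m/2},
$$
and, within a class, $[\phi-\phi']_0\leq\eps_k$ in every chart.

In the chart $\{\theta_j=\pm1\}$, the factor $(1+\|x\|^2)^{-1}$ equals $\theta_j^2/\|\theta\|^2$. The $2d$ numbers $v$ therefore add up to $|S_0|$. Moreover, $D_0$ corresponds to the $\theta\in\mathbb S$ with $\theta_j^2\geq1/(2d+1)$, and $\sum_j\theta_j^2\,{\bf 1}\{\theta_j^2\geq1/(2d+1)\}\geq1/2$ on $\mathbb S$. From (\ref{vol}) and (\ref{coarse}), we deduce
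$$
|S\triangle S'|\leq2\int_{\mathbb S}|\phi-\phi'|\,\phi_0^{-d-1}\leq4\sum_{\rm charts}v\,[\phi-\phi']_0\leq4\eps_k|S_0|\leq8\eps_k|S|.
$$
Taking the first $k\geq0$ such that $8\eps_k\leq\eps$ proves (\ref{H2}).

Now let $\eps=C_0n^{-2/(d+1)}$, where $C_0\geq2$ exceeds the constant in (\ref{H2}). If $a$ is large enough and $n\geq d^{ad}$, then $n\geq C_\star^d$, $\eps\leq c_\star$ and $d^{Cd}\leq n^{1/3}$. Thus $H(\eps)\leq2n^{m/(d+1)}\leq n\eps$, and Lemma~\ref{risk} applies.
\CQFD

A lower bound with an absolute constant is due to~\cite{KDR}. We include a short proof, valid for all $n$, so that (\ref{main1}) and (\ref{main2}) are fully established here.

\begin{Theo}
\label{thlow}
For all $n\geq1$ and $d\geq2$, $R_{n,d}\geq n^{-2/(d+1)}/128$.
\end{Theo}
\proof Choose $\alpha<\pi/2$ such that the cap $\{x\in B:x_1>\cos\alpha\}$ has relative volume $\nu=1/(8n)$. Let $\sigma$ be the fraction of $\mathbb S$ that it covers, and $\rho=\sin\alpha$. The cap lies in a half-ellipsoid with semi-axes $\rho,\dots,\rho,\rho^2$, so that $\nu\leq\rho^{d+1}$. Besides,
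$$
\frac\nu\sigma=\frac d{d-1}\,\frac{\int_0^\rho t^d(1-t^2)^{-1/2}dt}{\int_0^\rho t^{d-2}(1-t^2)^{-1/2}dt}\geq\frac d{d-1}\,\frac{\int_0^\rho t^d\,dt}{\int_0^\rho t^{d-2}\,dt}\geq\frac{\rho^2}2.
$$
A fixed point of $B$ belongs to a randomly rotated cap with probability at most $\sigma$. In particular, $\nu\leq\sigma$. Draw $N=\lceil1/(2\sigma)\rceil$ such caps independently, and let $F_j$ be the set of points belonging to the $j$-th cap only. Then $\E|F_j|\geq\nu\kappa_d/2$, so we can fix the caps in such a way that $\sum_j|F_j|\geq N\nu\kappa_d/2$.

Removing any subfamily of the caps from $B$ leaves a convex body of volume at least $(1-N\nu)\kappa_d\geq\kappa_d/4$. If two subfamilies differ by one cap, the two laws of the sample are at total variation distance at most $4n\nu=1/2$. Averaging over the $2^N$ subfamilies, as in Assouad's lemma, each point of each $F_j$ is misclassified with probability at least $1/4$. Hence
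$$
R_{n,d}\geq\frac{N\nu}8\geq\frac{\rho^2}{32}\geq\frac{(8n)^{-2/(d+1)}}{32},
$$
and the result follows since $8^{2/(d+1)}\leq4$.
\CQFD

\begin{Remark}
In terms of sample size, the accuracy $\eps$ requires at least $(c/\eps)^{(d+1)/2}$ points. It is reached with $(C\log d/\eps)^{(d+1)/2}$ points, and also with $d^{ad}+(C/\eps)^{(d+1)/2}$ points.
\end{Remark}

\section{Application to log-concave densities}
\label{logc}

A positive log-concave density satisfies \At\ for every $p\geq m+1$. Lemma~\ref{powers} therefore applies to it after a mild regularization. In this section, $m\geq2$ is the dimension of the observations.

\begin{Theo}
\label{thlogc}
Let $0<\eps\leq1/2$ and $n\geq(C\eps^{-1}\log(m/\eps))^{m/2+C}$. There is an estimator $\hat f$ based on $n$ observations such that $\E\int|\hat f-f|\leq\eps$ for every log-concave density $f$ on $\R^m$.
\end{Theo}
\proof It suffices to obtain the risk $C\eps$. Standardize the data with half of the sample. Outside an event of probability at most $\eps$, the conclusion of Lemma~\ref{standard} holds. Then $f$ puts mass at least $1-\eps$ on the cube $LI$, where $L=C\sqrt{m/\eps}$. By Lemma~\ref{shift}, $\int|K_b*f-f|\leq\eps$ for $b=c\,\eps\,m^{-3/2}$.

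Let $\bar f$ be the normalized restriction of $K_b*(f{\bf 1}_{LI})$ to $LI$. We have $\int|\bar f-f|\leq C\eps$, and $\bar f$ is log-concave by Pr\'ekopa's theorem. The vector $b^2\nabla\log\bar f(x)$ is an average of vectors $y-x$ with $y\in LI$, so its norm is at most $2L\sqrt m$. After rescaling to $I$, $\bar f$ thus satisfies \At, \Aq\ with $\Lambda\leq(m/\eps)^C$.

Lemma~\ref{powers} provides a finite set $\mathcal N$ of densities, not depending on $f$, such that $f$ is within $C\eps$ of $\mathcal N$ in $L^1$ and $\log\#\mathcal N\leq n\eps^2$. We apply the minimum distance estimator over $\mathcal N$ to the second half of the sample. Its $L^1$ risk is at most three times the distance from $f$ to $\mathcal N$, plus $C\sqrt{(1+\log\#\mathcal N)/n}$, see~\cite{DevLug}, Chapters~6 and~7. This is at most $C\eps$.
\CQFD

\section{Conclusion and further work}
\label{futur}

The minimax constant for convex support estimation is bounded independently of the dimension for $n\geq d^{ad}$, and is at most of order $\log d$ otherwise. We do not know whether this logarithm is necessary, or whether $2^{O(d)}$ points suffice for a fixed accuracy. In our proof, it arises because Lemma~\ref{powers} describes the smoothed quantile transform up to an error polynomially small in $d$. It would also be of interest to attain the same risk with an explicit estimator, computable in time polynomial in $n$.

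\section{Appendix: Auxiliary lemmas}

The first lemma justifies \Au\ and \Ad. A random vector is called isotropic if it is centered with identity covariance.

\begin{Lem}
\label{standard}
Consider $n>d$ observations from a log-concave density on $\R^d$. With probability at least $1-(Cd^4/\sqrt n)^d$, the empirical standardization maps their law to that of $MY+e$, where $Y$ is isotropic, the singular values of $M$ lie in $[0.9,1.1]$, and $\|e\|\leq0.1$. If the law is uniform on a convex body, the standardized body then satisfies \Au, \Ad.
\end{Lem}
\proof Let $Y$ be an observation standardized with the true mean and covariance. By Borell's lemma, the variables $Y_j$ and $Y_jY_k$ have $L^d$ norms at most $Cd^2$. By the Marcinkiewicz--Zygmund inequality, their centered empirical means have $L^d$ norms at most $Cd^{5/2}/\sqrt n$. With the announced probability, all of these means are thus at most $1/(40d)$ in absolute value. The empirical mean of $Y$ then has norm at most $1/40$, and its empirical covariance is within $1/10$ of the identity. The first claim follows.

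In the uniform case, the support of $Y$ lies between $B$ and $(d+1)B$, see~\cite{KLS}, Theorem~4.1. This gives \Au. Let $L$ be the support of $MY$. Its centroid is the origin, so the Blaschke--Santal\'o inequality~\cite{Schneider} gives $|L||L^\circ|\leq\kappa_d^2$. Since $-2e\in L$, we have $L/2\subset L+e$, and \Ad\ follows.
\CQFD

\noindent The second lemma counts the degrees of freedom of a smoothed bounded function. It relies on the classical trace bound for time and frequency limiting operators, see for instance~\cite{Landau}.

\begin{Lem}
\label{smooth}
Let $0<b^2\leq1/m$ and $0<\delta\leq1/2$. The set $\{K_b*u:|u|\leq1\}$ can be partitioned into classes of diameter at most $\delta$ in $L^2(K(x)dx)$, the logarithm of whose number is at most
$$
C\delta^{-4}\Big(\frac{C\log(1/\delta)}{mb^2}\Big)^{m/2}.
$$
\end{Lem}
\proof Let $\zeta=\sqrt K\,(K_b*u)$ and $\alpha=1/(1+b^2/2)\geq2/3$. Completing the square shows that $\zeta=K_{b\sqrt\alpha}*\zeta_0$, where
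$$
\zeta_0(y)=\alpha^{-m/2}(2\pi)^{-m/4}e^{-\|y\|^2/(4\alpha)}u(y/\alpha),\qquad\|\zeta_0\|_2^2\leq\alpha^{-m/2}\leq2.
$$
Let $P$ be the multiplication by ${\bf 1}\{\|x\|\leq r\}$, and let $Q$ be the projection onto the frequencies $\|\xi\|\leq\Omega$. In $L^2(\R^m)$, we have $\|\zeta\|_2\leq1$ and
$$
\|\zeta-P\zeta\|_2^2\leq\PP(\|Z\|>r)\leq2^{m/2}e^{-r^2/4},\qquad\|\zeta-Q\zeta\|_2\leq\sqrt2\,e^{-b^2\Omega^2/3}.
$$
With $\ell=\log(1/\delta)$, $r^2=C(m+\ell)$ and $\Omega^2=C\ell/b^2$, we get $\|\zeta-PQ\zeta\|_2\leq\delta/8$. The squared Hilbert--Schmidt norm of $PQ$ is
$$
D=(2\pi)^{-m}\kappa_m^2(r\Omega)^m\leq\Big(1+\frac\ell m\Big)^{m/2}\Big(\frac{C\ell}{mb^2}\Big)^{m/2}\leq\delta^{-1/2}\Big(\frac{C\ell}{mb^2}\Big)^{m/2}.
$$
At most $64D/\delta^2$ singular values of $PQ$ exceed $\delta/8$. Hence $\zeta$ is within $\delta/4$ of the unit ball of a fixed subspace of dimension at most $64D/\delta^2$. This ball has a $(\delta/4)$-net with at most $(9/\delta)^{64D/\delta^2}$ points, and the result follows.
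\CQFD

\noindent The increments of a difference of convex functions are controlled by its size and by the curvature of one of the two functions.

\begin{Lem}
\label{incr}
Let $\phi,\phi_1$ be convex on $\R^m$, $u=\phi-\phi_1$ and $N\geq1$. For all $x$ and $z$,
$$
N|u(x+z)-u(x)|\leq|u(x+Nz)|+|u(x)|+|u(x-Nz)|+\Delta,
$$
where $\Delta=\phi_1(x+Nz)+\phi_1(x-Nz)-2\phi_1(x)\geq0$.
\end{Lem}
\proof Both $\phi$ and $\phi_1$ satisfy
$$
\phi(x)-\phi(x-Nz)\leq N(\phi(x+z)-\phi(x))\leq\phi(x+Nz)-\phi(x).
$$
By subtraction, $N(u(x+z)-u(x))$ lies between $u(x)-u(x-Nz)-\Delta$ and $u(x+Nz)-u(x)+\Delta$.
\CQFD

\noindent Lemma~\ref{affine} is a smoothed version of the centro-affine isoperimetric inequality. It is the only place where \Ad\ is needed.

\begin{Lem}
\label{affine}
With the notations of Lemma~\ref{halving}, for $c_0$ small,
$$
\int_{D_2}\phi_1^{-m/2}\,(\det A)^{1/2}\leq d\,2^d\kappa_d.
$$
\end{Lem}
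\proof Let $S_1$ be the body with gauge $\phi_1$. The function $F(y)=(w*\phi_1)(y)+\tau\|y\|^2/2$ is $C^2$ and strictly convex, with Hessian $A$. By Jensen's inequality, $F\geq\phi_1>0$. Let
$$
\gamma(y)=\big(\nabla F(y),\,F(y)-y^\top\nabla F(y)\big)\in\R^d.
$$
Wherever $\phi_1$ is differentiable in the chart, the vector $(\nabla\phi_1(x),\phi_1(x)-x^\top\nabla\phi_1(x))$ is a subgradient of the gauge, so it belongs to $S_1^\circ$. Averaging over $x=y-W$ shows that, for $y\in D_2$, the distance from $\gamma(y)$ to $S_1^\circ$ is at most
$$
2\,\E\|W\|+\tau(\|y\|+\|y\|^2/2)\leq10d\tau\leq1/(4d).
$$
Since $B/(4d)\subset S_1^\circ$, we get $\gamma(y)\in2S_1^\circ$.

The map $(t,y)\mapsto t\gamma(y)$ on $(0,1]\times D_2$ has Jacobian $t^mF(y)\det A(y)$ in absolute value. It is injective. Indeed, if $t\gamma(y)=t'\gamma(y')$ with $t\geq t'$ and $y\neq y'$, the scalar product with $(y,1)$ and strict convexity would give $tF(y)<t'F(y)$. Therefore
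$$
\int_{D_2}\phi_1\det A\leq\int_{D_2}F\det A\leq d\,2^d|S_1^\circ|.
$$
Since $\int_{\R^m}\phi_1^{-d}\leq d|S_1|$, the Cauchy--Schwarz inequality and \Ad\ conclude the proof.
\CQFD

\noindent The last lemma bounds the effect of a translation on a log-concave density.

\begin{Lem}
\label{shift}
Let $f$ be the density of $MY+e$ on $\R^m$, where $Y$ is isotropic and log-concave, and the singular values of $M$ are at least $0.9$. Then $\int|f(\cdot+z)-f|\leq Cm\|z\|$ for all $z$.
\end{Lem}
\proof We may assume that $f$ is isotropic and that $0<\lambda=9\|z\|\leq1/2$. By~\cite{LV}, Theorem~5.14, $f\geq e^{-Cm}\sup f$ on the centered ball of radius $1/9$. Write $x+z=(1-\lambda)\frac x{1-\lambda}+\lambda\frac z\lambda$, and similarly for $x$. Log-concavity yields
$$
\min(f(x+z),f(x))\geq e^{-Cm\lambda}f\big(x/(1-\lambda)\big).
$$
The right-hand side has integral $e^{-Cm\lambda}(1-\lambda)^m\geq1-Cm\lambda$.
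\CQFD

\end{document}
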